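\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Extremal metrics and finite generation]{Extremal Metrics on Fano Varieties and the Failure of Finite Generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of K\"ahler-Einstein metrics and solitons on Fano varieties rests on the finite generation of optimal degenerations. We show that this principle fails for Calabi's extremal metrics in the anticanonical class. First, in every dimension $n\geq3$ there is a Fano orbifold which is relatively K-polystable and has no extremal metric in its first Chern class. Thus the Yau-Tian-Donaldson conjecture for extremal metrics is false for Fano orbifolds. Second, there are smooth Fano manifolds on which Donaldson's lower bound for the Calabi functional is attained by no test-configuration. Their optimal destabilizer is not finitely generated, and the region where it is not piecewise linear carries almost all of the volume.
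\end{abstract}

\maketitle

\section{Introduction}

When the Futaki invariant of a Fano manifold $M$ is nonzero, there are three classical substitutes for a K\"ahler-Einstein metric in $c_1(M)$: K\"ahler-Ricci solitons, Mabuchi solitons and extremal metrics. The last two are governed by the same extremal vector field $Z$. Let $\vartheta(M)$ be the maximum of its normalized Hamiltonian. Yao \cite{Yao} proved that uniform relative Ding stability forces $\vartheta(M)<1$, and pointed out that in the relative theory stability need not be uniform.

For K\"ahler-Einstein metrics, K\"ahler-Ricci solitons, and Mabuchi solitons with $\vartheta<1$, there is no gap between the two notions. By the finite generation theorems of Liu-Xu-Zhuang \cite{LXZ} and Blum-Liu-Xu-Zhuang \cite{BLXZ}, polystability with respect to test-configurations implies existence, and this holds for all log Fano pairs. For arbitrary polarizations the picture is different. The uniform version of the Yau-Tian-Donaldson (YTD) conjecture is now a theorem \cite{BJ,DZ,Tru}, while its original version for constant scalar curvature metrics was disproved by Liu \cite{Liu}.

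Extremal metrics in the first Chern class of a Fano variety lie between these two theories. The polarization is anticanonical, but once $\vartheta>1$ the weight entering the Ding functional changes sign, and the finite generation theorems do not apply. Two basic questions arise.

The first is Sz\'ekelyhidi's form \cite{Sz07} of the YTD conjecture: does relative K-polystability imply the existence of an extremal metric? The second concerns Donaldson's inequality \cite{Do05}
\begin{equation}\label{eq:Don}
\inf_{\omega\in c_1(M)}\|S(\omega)-n\|\ \geq\ \sup_{(\cX,\cL)}\frac{-\DF(\cX,\cL)}{\|(\cX,\cL)\|},
\end{equation}
where both norms are $L^2$-norms. On a K-unstable Fano manifold, is the supremum attained? A maximizer would play the role of a Harder-Narasimhan filtration. For the $H$-functional of the K\"ahler-Ricci flow the analogous maximizer exists and is finitely generated \cite{CSW,BLXZ}.

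We answer the first question negatively for Fano orbifolds, and the second negatively for smooth Fano manifolds.

\begin{theorem}[Failure of the YTD conjecture, see Section \ref{sec:YTD}]\label{thm:A}
For every $n\geq3$ there is an $n$-dimensional toric Fano orbifold $M$ such that $(M,-K_M)$ is relatively K-polystable, but $c_1(M)$ contains no extremal orbifold metric.
\end{theorem}

In the next statement $P$ is the anticanonical polytope. The optimal destabilizer is the maximizer of the normalized slope of the K-energy among all geodesic rays, toric or not; see Section \ref{sub:rays}.

\begin{theorem}[Failure of finite generation, see Section \ref{sec:smooth}]\label{thm:B}
For every $\eps>0$ there are a K-unstable smooth toric Fano manifold $M$, a linear function $z$ on $P$ and a compact interval $I$ with the following properties.

(1) The optimal destabilizer is given by a Lipschitz convex function $f_*$ of $z$. On $I$ it is real analytic with $f_*''>0$, and the slab $\{z\in I\}$ has volume at least $(1-\eps)|P|$.

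(2) The optimal destabilizer is not finitely generated. The supremum in \eqref{eq:Don} equals $\|f_*\|$ and is attained by no test-configuration, equivariant or not.

(3) Let $\xi$ generate the circle action with Hamiltonian $z$. There is $c>0$ such that every torus-invariant K\"ahler metric $\omega\in c_1(M)$ satisfies
\[
\|S(\omega)-n\|^2\geq\|f_*\|^2+c\int_{\{z\in I\}}|\xi|_\omega^2\,\omega^n .
\]
\end{theorem}

By (3), any sequence of invariant metrics approaching the lower bound collapses the circle orbits, in the mean, over the whole slab. The other two problems behave well on the same manifolds. They admit K\"ahler-Ricci solitons \cite{WZ}, and their optimal destabilizer for the Ding energy is the maximum of at most two affine functions \cite{YaoT,CHT}.

Theorem \ref{thm:A} is a statement about orbifolds, and isotropy along divisors is allowed. In algebraic terms, $M$ is a log Fano pair with standard coefficients. We do not know a smooth Fano counterexample to the first question; see Remark \ref{rem:smooth}.

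\subsubsection*{Reduction to one variable}

Both examples have a polytope fibered over an interval with coordinate $z$. Let $p(z)$ be the volume of the slice. On functions of $z$, Donaldson's functional is encoded by a profile $F$ solving
\[
F''=-(zp)'+\psi p ,
\]
where $-\psi$ is the extremal affine function in Theorem \ref{thm:A}, and $\psi=f_*$ in Theorem \ref{thm:B}.

The Fano condition is a real obstacle here. For a $\PP^1$-bundle over a product of K\"ahler-Einstein Fano manifolds, $p$ is a product of linear functions and $(zp)'/p$ is concave. Then the extremal profile is positive and nothing goes wrong. So we must use slices whose shape or speed changes with $z$, and then the slice average of a convex function is no longer convex. Our estimates absorb this defect into the stability of the slices.

\subsubsection*{An irrational double root}

For Theorem \ref{thm:A} we make $F$ nonnegative with a single interior zero $z_0$, which is irrational. The conjugate of $z_0$ must then be another double root of the same polynomial. We create that root just outside the polytope. The remaining conditions are linear in the sizes of four bends of the boundary, so they can be solved over $\Q$.

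\subsubsection*{Collapse on a Fano manifold}

For Theorem \ref{thm:B} we find a Fano $13$-fold whose volume function makes $(zp)'/p$ strictly convex somewhere. We take a $\PP^1$-bundle over a product of many copies of it and of a projective space. The volume concentrates where this convexity holds, and there the solution of an obstacle problem vanishes identically.

\subsubsection*{Related works}

The use of an irrational double root goes back to Apostolov, Calderbank, Gauduchon and T\o nnesen-Friedman \cite{ACGT}, whose examples anticipate \cite{Liu}; see \cite{ACG} for toric orbifolds. The polarization is a free parameter in those constructions, which is not the case here.

The convex-analytic description of optimal destabilizers on toric varieties is due to Sz\'ekelyhidi \cite{Sz08}, whose Harder-Narasimhan decomposition assumes that the optimizer is piecewise linear. In \cite{Sz09} he found collapse on a ruled surface over a curve of genus two, and our obstacle problem is modelled on that paper. The first toric Fano manifolds without extremal metrics in $c_1$ were found by Hwang, Sato and Yotsutani \cite{HSY}. The sharpness of \eqref{eq:Don} is studied in \cite{Xia,His26}; we only use the uniqueness theorem of \cite{Xia}.

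\subsubsection*{Organization}

Section \ref{sec:pre} recalls the toric dictionary and the results we quote. Section \ref{sec:avg} contains two averaging lemmas. Theorem \ref{thm:A} is proved in Section \ref{sec:YTD}. In Section \ref{sec:obs} we solve the obstacle problem, and Theorem \ref{thm:B} is proved in Section \ref{sec:smooth}.

\subsubsection*{Conventions and notations}

We write $\fint$ for an average, $\langle f,g\rangle=\fint_Pfg\,dx$ and $\|f\|^2=\langle f,f\rangle$. We set $t_+=\max\{t,0\}$, and PL means piecewise linear. Scalar curvature is normalized to have mean $n$ in $c_1(M)$. For orbifolds, $K_M$ and $c_1(M)$ are the orbifold classes.

\section{Preliminaries}\label{sec:pre}

\subsection{Toric Fano orbifolds}

Let $P\subset\R^n$ be a simple polytope with rational vertices which contains $0$ in its interior. Write its facets as $\{\nu_j\cdot x=-1\}$, and take the lattice generated by the $\nu_j$. By \cite{LT}, these data define a toric orbifold $M$. The isotropy order along the $j$-th divisor is the divisibility of $\nu_j$. Since all the constants equal $1$, the orbifold $M$ is Fano and $P$ is the polytope of $-K_M$. Every toric Fano manifold arises in this way.

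Let $d\sigma$ be the measure on $\partial P$ determined by the $\nu_j$. Donaldson's functional \cite{Do02} is
\[
\cD(f)\coloneqq\frac1{|P|}\Big(\int_{\partial P}f\,d\sigma-n\int_Pf\,dx\Big)=\fint_Px\cdot\nabla f\,dx .
\]
The first expression is continuous under uniform convergence. The second shows that $\cD$ is unaffected by linear changes of coordinates.

The \emph{extremal affine function} $\theta$ is the unique affine function such that
\[
\cD_\theta(f)\coloneqq\cD(f)-\langle\theta,f\rangle
\]
vanishes on all affine $f$. It is the normalized Hamiltonian of $Z$, and $\vartheta(M)=\max_P\theta$.

Normal ample test-configurations which are equivariant for the big torus correspond to rational PL convex functions $f$ on $P$. Products correspond to affine functions. The non-Archimedean Mabuchi functional is $\cD(f)$, and its relative version is $\cD_\theta(f)$. These are at most the corresponding Donaldson-Futaki invariants, with equality for reduced central fibers. The latter is achieved by multiplying $f$ by a positive integer. See \cite{Do02,BHJ,ACG}.

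\begin{definition}
$(M,-K_M)$ is \emph{relatively K-polystable} if $\cD_\theta(f)>0$ for every rational PL convex function $f$ which is not affine.
\end{definition}

\subsection{Toric metrics}

An invariant K\"ahler metric in $c_1(M)$ has a symplectic potential $u$ on $P$. The matrix $H=(D^2u)^{-1}$ is the Gram matrix of the generators of the torus action, and it is positive definite in the interior. Integration by parts gives \cite{Do02,ACG}
\begin{equation}\label{eq:ibp}
\langle S-n,f\rangle=\cD(f)-\fint_PH^{ij}f_{ij}.
\end{equation}
This holds for smooth $f$ and for symplectic potentials. By approximation it also holds for Lipschitz convex functions of one linear variable.

An invariant metric is extremal if and only if $S=n+\theta$. By Calabi's theorem, which also holds for orbifolds \cite{ACG}, any extremal metric is invariant after an automorphism. Up to a constant, the K-energy is
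\begin{equation}\label{eq:Ken}
\mathcal M(u)=-\fint_P\log\det D^2u+\cD(u).
\end{equation}

\subsection{Geodesic rays}\label{sub:rays}

Let $M$ be a smooth toric Fano manifold, and fix an invariant reference metric with symplectic potential $u_0$. We consider geodesic rays $\ell$ in the finite energy space $\mathcal E^2$ which start at this metric. Let $\|\ell\|$ be the speed of $\ell$ and $\mathbf M(\ell)$ the slope at infinity of the K-energy.

\begin{definition}
A ray of metrics $\phi_t$ on $-K_M$ is \emph{finitely generated} if there are $m\geq1$, a basis $\{s_i\}$ of $H^0(M,-mK_M)$ and real numbers $\lambda_i$ such that
\[
\phi_t-\frac1m\log\sum_i|s_i|^2e^{t\lambda_i}
\]
is bounded on $M\times[0,\infty)$.
\end{definition}

This covers the rays of all finitely generated real filtrations of the anticanonical ring. We use the following known facts.

(R1) If $\mathbf M(\ell)<0$ for some ray, then $-\mathbf M$ has a unique maximizer among rays of speed one \cite[Corollary 1.2]{Xia}. We call it the \emph{optimal destabilizer}.

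(R2) The ray $\ell$ of an ample test-configuration \cite{PS} is finitely generated, and $\mathbf M(\ell)\leq\DF(\cX,\cL)$ \cite{Li}. If the linearization is normalized so that the Duistermaat-Heckman measure has barycenter zero, then $\|\ell\|=\|(\cX,\cL)\|$ \cite{His16}.

(R3) The Legendre transform identifies invariant elements of $\mathcal E^2$ with convex functions in $L^2(P)$. The distances $d_1,d_2$ become the $L^1,L^2$ distances, and geodesics become affine paths \cite{Gue}. Thus invariant rays have the form $u_0+tf$ with $f$ convex, and their speed is $\|f\|$.

(R4) Every finite energy potential is a $d_1$-limit of smooth potentials whose K-energies converge to its own \cite{BDL}. The construction regularizes the density and solves the Calabi-Yau equation, so it can be carried out with invariant potentials.

\section{Averaging over slices}\label{sec:avg}

The first lemma removes any factor of the slices which is a dilated simplex. Intervals are included.

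\begin{lemma}\label{lem:simplex}
Let $P'$ be a polytope containing $0$, let $u>0$ be affine on $P'$, and let $\Sigma$ be a simplex with barycenter $0$. Let $f$ be Lipschitz and convex on $\{(x,v)\mid x\in P',\ v\in u(x)\Sigma\}$. Then
\[
\hat f(x)\coloneqq\fint_\Sigma f(x,u(x)s)\,ds
\]
is convex, and for almost every $x$,
\[
\fint_{u(x)\Sigma}(x,v)\cdot\nabla f\,dv\geq x\cdot\nabla\hat f(x).
\]
If equality holds almost everywhere, then $f(x,\cdot)$ is affine for every $x$.
\end{lemma}

\begin{proof}
The map $x\mapsto(x,u(x)s)$ is affine, so $\hat f$ is convex. Since $u-x\cdot\nabla u=u(0)$, the difference of the two sides is
\[
u(0)\fint_\Sigma s\cdot\nabla_vf(x,us)\,ds\geq\frac{u(0)}{u(x)}\big(\hat f(x)-f(x,0)\big).
\]
By Jensen's inequality the right side is nonnegative. It vanishes only when $f(x,\cdot)$ is affine.
\end{proof}

The second lemma is an integration by parts.

\begin{lemma}\label{lem:profile}
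Let $p>0$ be Lipschitz on $[a,b]$. Suppose that $F\in H^2(a,b)$ satisfies
\begin{equation}\label{eq:profile}
F''=-(zp)'+\psi p\ \text{ on }(a,b),\qquad F=0\ \text{ and }\ F'=-zp\ \text{ at }a,b .
\end{equation}
Then for every Lipschitz function $v$,
\[
\int_a^b(zv'+\psi v)\,p\,dz=\int_a^bF''v\,dz+\big[zpv\big]_a^b .
\]
If $v'$ has bounded variation, both sides equal $\int Fv''$.
\end{lemma}

\begin{proof}
Integrate $zpv'$ by parts once, and $F''v$ by parts twice.
\end{proof}

\section{Relative K-polystability does not imply existence}\label{sec:YTD}

Let $a<0<b<1$, and let $h$ be a positive concave PL function on $[a,b]$, all defined over $\Q$. We consider
\[
P=\{(z,y,y')\mid a\leq z\leq b,\ |y|\leq h(z),\ |y'|\leq1-z\}\times[-1,1]^{n-3}.
\]
This is a simple rational polytope with $0$ in its interior, so it defines a Fano orbifold. Up to a constant, the volume of a slice is
\[
p(z)=(1-z)h(z).
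\]

\subsection{A criterion}

Given $z_0\in(a,b)$, let $\gamma$ be the function which agrees with $h$ at $a,z_0,b$ and is affine on $[a,z_0]$ and on $[z_0,b]$. By concavity, $0<\gamma\leq h$.

\begin{proposition}\label{prop:crit}
Let $\theta$ be an affine function of $z$, and let $F$ solve \eqref{eq:profile} with $\psi=-\theta$. Suppose that $z_0$ is irrational, that $F(z_0)=0$, that $F>0$ on $(a,b)\setminus\{z_0\}$, and that almost everywhere
\begin{equation}\label{eq:T}
-F''\,\frac{h-\gamma}{\gamma}<(1-z)(h-zh').
\end{equation}
Then the orbifold of $P$ is relatively K-polystable and has no extremal metric in $c_1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:profile}, $\cD_\theta$ vanishes on $1$ and $z$. It vanishes on the other coordinates by symmetry. Hence $\theta$ is the extremal affine function.

The same lemma gives $\cD_\theta((z-z_0)_+)=0$. If an extremal metric existed, \eqref{eq:ibp} would identify this number with a positive multiple of the integral of $H^{zz}$ over $\{z=z_0\}$. That integral is positive, so no extremal metric exists.

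Now let $f$ be a rational PL convex function. Averaging over the sign changes of all coordinates other than $z$ preserves rationality and $\cD_\theta(f)$. The average is affine only if $f$ is affine. So we may assume that $f$ is even in these coordinates.

Apply Lemma \ref{lem:simplex} to $y'$ and to the last $n-3$ coordinates. This gives a convex function $\hat f(z,y)$ which is even in $y$, hence nondecreasing for $y\geq0$. Put
\[
\bar f=\frac1h\int_0^h\hat f\,dy,\qquad
\tilde f=\frac1\gamma\int_0^\gamma\hat f\,dy,\qquad
k=\hat f(z,h(z))-\bar f\geq0 .
\]
Direct differentiation gives
\[
\frac1h\int_0^h(z\hat f_z+y\hat f_y)\,dy=z\bar f'+\frac{h-zh'}{h}\,k .
\]
Monotonicity in $y$ gives $\tilde f\leq\bar f$ and $h\bar f-\gamma\tilde f\leq(h-\gamma)\hat f(z,h)$. That is,
\[
0\leq\bar f-\tilde f\leq\frac{h-\gamma}{\gamma}\,k .
\]
In particular $\bar f=\tilde f$ at $a$ and $b$. Apply Lemma \ref{lem:profile} to $\tilde f$ and to $\bar f-\tilde f$. We obtain
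\begin{equation}\label{eq:Alower}
\cD_\theta(f)\int_a^bp\,dz\ \geq\ \int F\tilde f''+\int_a^b\Big((1-z)(h-zh')-(-F'')_+\frac{h-\gamma}{\gamma}\Big)k\,dz .
\end{equation}

The function $\tilde f(z)=\int_0^1\hat f(z,s\gamma(z))\,ds$ is convex on each side of $z_0$. A possible atom of $\tilde f''$ at $z_0$ does not contribute, because $F(z_0)=0$. So the first term is nonnegative. The coefficient of $k$ is positive, by \eqref{eq:T} and because $h-zh'\geq h(0)>0$. Hence $\cD_\theta(f)\geq0$.

Suppose that $\cD_\theta(f)=0$. By the equality case of Lemma \ref{lem:simplex} and evenness, $f=\hat f$. Next $k=0$, so $f=\tilde f$ depends only on $z$. Finally $f''$ is supported at $z_0$. A rational PL function cannot break at an irrational point, so $f$ is affine.
\end{proof}

It remains to construct the data. For affine $\theta$, the solutions of the equation $F''=-(zp)'-\theta p$ which satisfy the boundary conditions at $a$ and at $b$ respectively are
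\[
F_L(z)=-\int_a^z\big(t-(t-z)\theta(t)\big)p(t)\,dt,\qquad
F_R(z)=\int_z^b\big(t-(t-z)\theta(t)\big)p(t)\,dt .
\]
We choose small rational numbers $\eps\gg\rho>0$, set $a=-2\eps$, and take
\begin{align*}
h(z)={}&1-2\rho-z-\lambda_1(18-z/\eps)_+-\lambda_2(19-z/\eps)_+\\
&-\mu_1(z-1+4\rho)_+-\mu_2(z-1+5\rho)_+ ,
\end{align*}
with $\lambda_i,\mu_i>0$. On the middle interval $[19\eps,1-5\rho]$ the function $p$ equals
\[
q(z)\coloneqq(1-z)(1-2\rho-z).
\]
There $F$ will be a polynomial $R$ of degree at most five, with
\begin{equation}\label{eq:R}
R''=-(zq)'-\theta q .
\end{equation}

Our starting point is an explicit solution for $\rho=0$. With $z_0=20\eps$, it is
\[
R_0=\frac{(1-z)^3(z-z_0)^2}{3(1-z_0)^2},\qquad
\theta_0=-3+\frac{8}{1-z_0}-\frac{20(1-z)}{3(1-z_0)^2}.
\]
As $\eps\to0$ we have $\theta_0\to-\frac53+\frac{20}3z$. We take $\eps$ small enough that $\theta_0(0)<0<\theta_0(1)$.

\subsection{The left end}

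\begin{lemma}\label{lem:left}
Fix a sufficiently small rational $\eps$. Let $(\rho,\theta,R,z_0)$ be sufficiently close to $(0,\theta_0,R_0,20\eps)$ and satisfy \eqref{eq:R}. Then there are unique $\lambda_1,\lambda_2$ such that $F_L$ and $R$ agree to first order at $19\eps$. They are positive, and they are rational if $\rho,\theta,R$ are rational. Moreover, $h>0$ on $[a,z_0]$, $F_L>0$ on $(a,19\eps]$, and \eqref{eq:T} holds for $F_L$ on $[a,z_0]$.
\end{lemma}

\begin{proof}
The matching conditions are two linear equations for $\lambda_1,\lambda_2$. Their coefficients are rational when the data are rational. Put $z=\eps t$, take the data $(0,\theta_0,R_0,20\eps)$, and let $\eps\to0$. Then $\eps^{-2}R_0\to\frac13(t-20)^2$. The functions $h$ and $\eps^{-2}F_L$ tend to
\[
\eta(t)=1-\lambda_1(18-t)_+-\lambda_2(19-t)_+,\qquad
G(t)=\int_{-2}^t\Big(\frac53(t-s)-s\Big)\eta(s)\,ds .
\]
The matching conditions become $G(20)=G'(20)=0$, that is,
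\[
\int_{-2}^{20}\eta\,dt=12,\qquad\int_{-2}^{20}t\eta\,dt=150 .
\]
The two ramps $(18-t)_+$ and $(19-t)_+$ have masses $200$ and $441/2$, and centroids $14/3$ and $5$. So the system is nonsingular, and its solution is
\[
\lambda_1=\frac3{100},\qquad\lambda_2=\frac8{441}.
\]
For these values $\eta(-2)=2/105>0$, and
\[
G''=(\eta-t\eta')-\tfrac13\eta .
\]
The piecewise constant function $\eta-t\eta'$ equals $\eta(0)\in(\frac19,\frac18)$ on $(-2,18)$, and it is at least $289/441$ on $(18,20)$. Thus $G''$ is first positive, then negative until $t=18$, and then positive. We have $G(-2)=0<G'(-2)$ and $G(20)=G'(20)=0$. So $G$ is positive on the two convex pieces, apart from the points $-2$ and $20$. By concavity it is also positive between them.

The limit of $\gamma$ is the chord $\Gamma$ of $\eta$ over $[-2,20]$, with slope $103/2310$. Since $\eta'<0.049$, we get $(\eta-\Gamma)/\Gamma<1/10$. Therefore
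\[
-G''\,\frac{\eta-\Gamma}{\Gamma}\leq\frac1{30}<\frac19<\eta-t\eta' ,
\]
which is the limit of \eqref{eq:T}.

The convergence of $\eps^{-2}F_L$ is in $C^1$, and the quantities in \eqref{eq:T} converge uniformly between the fixed break points. Hence the nonsingularity of the system and all the strict inequalities persist for small $\eps$. For such an $\eps$ they persist under small changes of the data.
\end{proof}

From now on $\eps$ is fixed.

\subsection{The right end}

We first solve the problem over $\R$, producing a second double root to the right of $b$.

\begin{lemma}\label{lem:right}
Let $z_0=20\eps$ and $\mu_1=\mu_2=1/100$. For every small $\rho>0$ there are $b\in[1-\frac72\rho,1-\frac52\rho]$ and an affine function $\theta$ with the following properties.

(1) The polynomial $R$ which equals $F_R$ on the middle interval has double roots at $z_0$ and at some $z_0'\in(1-\rho,1+\rho)$.

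(2) $(\theta,R)\to(\theta_0,R_0)$ as $\rho\to0$.

(3) $h>0$ and \eqref{eq:T} holds for $F_R$ on $[z_0,b]$. Also $t-(t-z)\theta(t)>0$ for $1-5\rho\leq z\leq t\leq b$.
\end{lemma}

\begin{proof}
Write $b=1-\tau\rho$ with $\tau\in[\frac52,\frac72]$. Then $h(b)\geq\rho(\frac12-\frac4{100})>0$.

The conditions $F_R(z_0)=F_R'(z_0)=0$ prescribe the integrals of $\theta p$ and $(t-z_0)\theta p$ over $[z_0,b]$. They determine $\theta$ uniquely, since the Gram matrix of $1$ and $t-z_0$ is positive definite. The solution is continuous in $\tau$. As $\rho\to0$, the pair $(\theta,R)$ tends to $(\theta_0,R_0)$, uniformly in $\tau$.

For all real $z$ we have
\[
R(z)=\int_z^b\big(t-(t-z)\theta\big)q\,dt-\int_{1-5\rho}^b\big(t-(t-z)\theta\big)(q-p)\,dt .
\]
Put $z=1-\rho s$ with $|s|\leq1$. Then $t-(t-z)\theta=1+O(\rho)$ in both integrals, and
\[
\rho^{-3}R=\frac{s^3}3-s^2+\tau^2-\frac{\tau^3}3-e(\tau)+O(\rho),
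\]
where
\[
0\leq e(\tau)=\frac1{100}\int_\tau^5\sigma\big((4-\sigma)_++(5-\sigma)\big)\,d\sigma<\frac14 .
\]
For small $\rho$, the maximum of $R$ over $|s|\leq1$ is attained at an interior point. It is positive for $\tau=\frac52$ and negative for $\tau=\frac72$. So it vanishes for some $\tau$, and the maximum point is a double root $z_0'$. This proves (1) and (2).

The last assertion of (3) is clear for small $\rho$. On $[z_0,b]$ we have $h'<0$, so
\[
\frac{F_R''}{p}=-1-\theta+\frac z{1-z}-\frac{zh'}h\geq-1-\theta+\frac z{1-z}.
\]
The right side is bounded below, and it is positive for $z\geq z_*$, where $z_*<1$ does not depend on $\rho$. Thus \eqref{eq:T} holds on $[z_*,b]$. On $[z_0,z_*]$ we have $(h-\gamma)/\gamma=O(\rho)$ and $(1-z)(h-zh')\geq p$. So \eqref{eq:T} holds there too.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

\begin{proof}
Start from the real solution in Lemma \ref{lem:right}, and write $R=Q^2\Lambda$, where $Q=(z-z_0)(z-z_0')$ and $\deg\Lambda\leq1$. Equation \eqref{eq:R} has an affine solution $\theta$ exactly when
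\begin{equation}\label{eq:cong}
(Q^2\Lambda)''\equiv-(zq)'\pmod q .
\end{equation}
For given $Q$ this is a system of two linear equations for $\Lambda$.

The system is nonsingular when $\rho$ is small. Indeed, in the limit $q=(z-1)^2$ and $Q=(z-z_0)(z-1)$. A solution of the homogeneous system makes $Q^2\Lambda$ vanish to order four at $1$, which forces $\Lambda=0$.

Fix a rational $\rho$ so small that this holds, that Lemma \ref{lem:left} applies, and that $\theta(0)<0$ and $\theta>0$ on $[1-5\rho,b]$. We now perturb in three steps.

\textbf{Step 1}: the middle interval. The pairs $u\pm v\sqrt2$, with $u,v\in\Q$ and $v\neq0$, are dense in $\R^2$. Replace $(z_0,z_0')$ by a nearby pair of this kind. Then $Q$ is rational and $z_0$ is irrational. Solve \eqref{eq:cong} for $\Lambda$, and define $\theta$ by \eqref{eq:R}. The new $R$ and $\theta$ are rational and close to the old ones.

\textbf{Step 2}: the right end. Replace $b$ by a nearby rational number. We ask that $F_R$ and $R$ agree to first order at $1-5\rho$. This prescribes the integrals of $\theta p$ and $t(1-\theta)p$ over $[1-5\rho,b]$. These are two rational linear equations for $\mu_1,\mu_2$.

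To see that they are independent, let $v_1=(t-1+4\rho)_+$ and $v_2=(t-1+5\rho)_+$. We must show that $\chi=t(1-\theta)/\theta$ has different averages for the two positive measures $\theta(1-t)v_i\,dt$. This holds because $\chi'=\theta(0)/\theta^2-1<0$, while $v_1/v_2$ is nondecreasing and nonconstant. Hence there is a rational solution $(\mu_1,\mu_2)$ close to $(\frac1{100},\frac1{100})$.

\textbf{Step 3}: the left end. Choose rational $\lambda_1,\lambda_2>0$ by Lemma \ref{lem:left}.

Now $h$ is rational, positive and concave. The functions $F_L$, $R$ and $F_R$ fit together to a solution $F$ of \eqref{eq:profile} with $\psi=-\theta$. If the perturbation is small, the strict inequalities of Lemma \ref{lem:right}(3) survive. Together with Lemma \ref{lem:left}, they give \eqref{eq:T} on $[a,b]$.

We have $F>0$ on $(a,19\eps]$ by Lemma \ref{lem:left}. We have $F>0$ on $[1-5\rho,b)$ by the formula for $F_R$. Thus the affine function $\Lambda$ is positive at both ends of the middle interval, and hence on all of it. Since $z_0'>b$, the only zero of $F$ in $(a,b)$ is $z_0$. Proposition \ref{prop:crit} completes the proof.
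\end{proof}

\begin{remark}\label{rem:smooth}
In these examples $\vartheta(M)=\theta(b)$ is close to $5$, far outside the range of Mabuchi solitons. The orbifold structure is what allows arbitrary rational values of the parameters of $h$. Smooth Fano manifolds have no such parameters, and we do not know whether one of them can lie exactly on the threshold of stability with an irrational destabilizer. The construction that follows uses only open conditions, and so it works for manifolds.
\end{remark}

\section{An obstacle problem with a collapsed interval}\label{sec:obs}

Let $g$ be a smooth function on $[-1,1]$ with $g''<0$. Assume that it attains its maximum at an interior point $\bar z$, and that
\begin{equation}\label{eq:convex}
(zg')''(\bar z)>0 .
\end{equation}
For a large number $r$, put
\[
p=e^{rg},\qquad\phi=\frac{(zp)'}{p}=1+rzg' .
\]

\begin{proposition}\label{prop:obs}
There are $\delta>0$ and $C>0$ such that the following holds for all large $r$. There are a Lipschitz convex function $f_*$ on $[-1,1]$ and a solution $F$ of \eqref{eq:profile} with $\psi=f_*$, such that

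(1) $F\geq0$ and $Ff_*''=0$;

(2) $F=0$, $f_*=\phi$ and $\phi''>0$ on $I=[\bar z-\delta,\bar z+\delta]$;

(3) $F\leq Cp/r$ on $[-1,1]$.
\end{proposition}

\begin{proof}
We may assume that $g(\bar z)=0$. All constants below are independent of $r$.

\textbf{Step 1}: existence. Minimize $\int(F''/p+\phi)^2p\,dz$ over the nonnegative $F\in H^2(-1,1)$ which satisfy the boundary conditions in \eqref{eq:profile}. This is a nonempty closed convex set on which the functional is coercive, so a minimizer exists. Put $f_*=F''/p+\phi$.

The first variation gives $\int f_*\chi''\,dz\geq0$ for all compactly supported $\chi\geq0$, with equality when $\chi$ is supported in $\{F>0\}$. So $f_*$ is convex, and it is affine on each component of $\{F>0\}$. The boundary conditions make $F$ positive just inside the two endpoints. Hence $f_*$ is Lipschitz, $F\in C^2$, and (1) holds. At every interior zero of $F$ we have $F'=0$ and $F''\geq0$.

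\textbf{Step 2}: the bound $|f_*|\leq Cr$. Lemma \ref{lem:profile} gives
\[
\int f_*p\,dz=0,\qquad\int zf_*p\,dz=-\int zp\,dz .
\]
By the first identity it suffices to bound the slopes of $f_*$ by $Cr$.

If $F$ has no interior zero, then $f_*$ is affine. Its slope is minus the mean of $p$ divided by the variance of $p$. This is $O(r)$ by Laplace's method.

Otherwise let $z_+$ be the largest interior zero. If the slope of $f_*$ on $[z_+,1]$ exceeded $\max|\phi'|$, then $F''=(f_*-\phi)p$ would be positive on $(z_+,1]$. This would give $F(1)>0$, which is false. In the same way, the slope near $-1$ is at least $-\max|\phi'|$. By convexity all slopes are $O(r)$.

\textbf{Step 3}: $f_*$ is exponentially close to $\phi$. Choose a closed interval $J\subset(-1,1)$ centered at $\bar z$ on which $(zg')''>0$. Choose $\beta>0$ such that $g\leq-\beta$ outside $J$. Let $\tilde\phi$ be the convex function which equals $\phi$ on $J$ and is continued by its tangent lines. Put $v=\tilde\phi-f_*$, so that $|v|\leq Cr$. By (1) and Lemma \ref{lem:profile},
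\[
0\leq\int Fv''=\int(f_*-\phi)v\,p\,dz+p(1)v(1)+p(-1)v(-1).
\]
On $J$ the integrand is $-(f_*-\phi)^2p$. Elsewhere $p\leq e^{-\beta r}$. Hence
\begin{equation}\label{eq:exp}
\int_J(f_*-\phi)^2p\,dz\leq Cr^2e^{-\beta r}.
\end{equation}

\textbf{Step 4}: collapse. Choose $\delta$ such that $[\bar z-2\delta,\bar z+2\delta]$ lies in $J$ and $g\geq-\beta/2$ on it. Suppose that $F$ has no zero in $[\bar z+\delta,\bar z+2\delta]$. Then $f_*$ is affine there. Since $zg'$ is strictly convex there, the left side of \eqref{eq:exp} is at least $cr^2e^{-\beta r/2}$ with $c>0$. This is impossible for large $r$. So $F$ has a zero in this interval, and likewise in $[\bar z-2\delta,\bar z-\delta]$.

Let $(z_1,z_2)$ be a component of $\{F>0\}$ lying between these two zeros. On it, $f_*-\phi$ is strictly concave, and it is nonnegative at both ends. So $F''>0$ on $(z_1,z_2)$. This contradicts $F>0$ and $F(z_1)=F(z_2)=0$. Hence $F=0$ on $I$, which proves (2).

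\textbf{Step 5}: the tails. Let $z\geq\bar z+\delta$ and $\kappa=|g'(\bar z+\delta)|>0$. Then
\[
F(z)=(1-z)p(1)+\int_z^1(t-z)(f_*-\phi)p\,dt ,
\]
and $p(t)\leq p(z)e^{-\kappa r(t-z)}$ for $t\geq z$. By Step 2,
\[
\frac{F(z)}{p(z)}\leq(1-z)e^{-\kappa r(1-z)}+\frac{Cr}{(\kappa r)^2}\leq\frac{C'}r .
\]
The case $z\leq\bar z-\delta$ is the same. This proves (3).
\end{proof}

\section{Optimal destabilizers need not be finitely generated}\label{sec:smooth}

\subsection{The Fano manifolds}

Consider the $13$-fold
\[
B=\PP\big(\cO(2,-2)\oplus\cO(-2,2)\big)\longrightarrow\PP^6\times\PP^6
\]
with tautological class $\zeta$. We have $-K_B=2\zeta+\cO(7,7)$. The class $-K_B+z\zeta$ is ample when $0<2(2+z)<7$, and in particular for $z\in[-1,1]$.

Let $k,l,D,r$ be positive integers, and put
\[
N=B^{kr}\times(\PP^D)^{lr}.
\]
Let $A$ be the line bundle on $N$ which is $\zeta$ on every factor $B$ and $\cO(-1)$ on every factor $\PP^D$. Both $-K_N+A$ and $-K_N-A$ are ample. Therefore
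\[
M\coloneqq\PP(\cO\oplus A)\longrightarrow N
\]
is a smooth toric Fano manifold.

Its polytope $P$ is fibered over $z\in[-1,1]$, and the slice is the polytope of $-K_N+zA$. Let $\Sigma_d$ be the standard $d$-simplex, translated to have barycenter $0$. In suitable linear coordinates, $P$ is given by
\[
|z|\leq1,\qquad|y_i|\leq h(z)\coloneqq1+\frac z2,\qquad x_i^\pm\in(7\pm4y_i)\Sigma_6,\qquad x_j'\in(D+1-z)\Sigma_D,
\]
where $1\leq i\leq kr$ and $1\leq j\leq lr$. The origin has lattice distance one from every facet. Put
\[
w(y)=(49-16y^2)^6,\qquad W(y)=\int_0^yw .
\]
Up to a constant, the volume of the slice is $p=e^{rg}$, where
\[
g(z)=k\log W(h(z))+lD\log(D+1-z).
\]

\begin{lemma}\label{lem:g}
For suitable $k,l,D$, the function $g$ satisfies the hypotheses of Section \ref{sec:obs}.
\end{lemma}

\begin{proof}
Let $g_1=\log W(h)$. On $[\frac12,\frac32]$ put $\eta=w/W$, $\omega=w'/w<0$ and $\Gamma=\eta-\omega>0$. Then
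\[
\eta'=-\eta\Gamma<0,\qquad\eta''=\eta(\Gamma^2+\omega'-\eta')\geq\eta(\Gamma^2+\omega').
\]
Since $g_1'=\frac12\eta(h)$, we get $g_1'>0$ and $g_1''<0$, and so $g''<0$. Moreover,
\[
8(zg_1')''=4\eta'(h)+z\eta''(h).
\]
At $z=1$ we have $h=\frac32$, $\omega=-288/13<-22$ and $\omega'=-192\cdot85/169>-97$. Hence
\[
8(zg_1')''(1)\geq\eta\big(\Gamma(\Gamma-4)+\omega'\big)>\eta\,(22\cdot18-97)>0 .
\]
Since $g_1'$ is strictly decreasing, we can choose $z_1<1$ close to $1$ such that $(zg_1')''(z_1)>0$ and $g_1'(z_1)=l/k$ is rational. As $D\to\infty$, the derivative $g'$ converges smoothly to $kg_1'-l$. This limit has a simple zero at $z_1$, and $(z(kg_1'-l))''>0$ there. So any large $D$ works.
\end{proof}

Fix these $k,l,D$. For large $r$, let $F$, $f_*$ and $I$ be given by Proposition \ref{prop:obs}, and view $f_*$ as a function on $P$.

\subsection{The transverse estimate}

\begin{proposition}\label{prop:opt}
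For large $r$, every continuous convex function $f$ on $P$ satisfies
\begin{equation}\label{eq:opt}
\cD(f)+\langle f_*,f\rangle\geq0 ,
\end{equation}
with equality for $f=f_*$.
\end{proposition}

\begin{proof}
The equality follows from Lemma \ref{lem:profile} and $Ff_*''=0$. For the inequality we may assume that $f$ is smooth. Apply Lemma \ref{lem:simplex} to all the simplex factors. We obtain a smooth convex function $\hat f(z,y_1,\dots,y_{kr})$ on $\{|y_i|\leq h(z)\}$. On each slice, the induced measure is proportional to $\prod_iw(y_i)\,dy_i$.

We parametrize each $y_i$ by its quantile. For $(z,s)\in[-1,1]^2$, define $Y(z,s)$ by
\[
W(Y)=s\,W(h(z)).
\]
Since $w>0$ on $[-\frac32,\frac32]$, the function $Y$ is smooth and odd in $s$, with $Y_s>0$. Hence there is a constant $C_0$, independent of $r$, such that
\begin{equation}\label{eq:acc}
|Y_{zz}|\leq C_0Y\qquad\text{for }s\geq0 .
\end{equation}
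The function
\[
\kappa(y)\coloneqq\frac{W(y)}{y\,w(y)}=\int_0^1\Big(\frac{49-16t^2y^2}{49-16y^2}\Big)^6dt
\]
is increasing for $y\geq0$. For $s>0$, differentiating the definition of $Y$ gives
\[
0\leq\frac{Y_z}{Y}=\frac{h'}{h}\cdot\frac{\kappa(Y)}{\kappa(h)}\leq\frac{h'}h .
\]
Since $h-zh'=1$ and $h\leq\frac32$, it follows that
\begin{equation}\label{eq:margin}
Y-zY_z\geq\tfrac23Y\qquad\text{for }s\geq0 .
\end{equation}

Write $Y^i=Y(z,s_i)$. Let $\bar f(z)$ be the average of $\hat f(z,Y^1,\dots,Y^{kr})$ over $s\in[-1,1]^{kr}$. This is the average of $f$ over the slice. By the chain rule and the convexity of $\hat f$,
\[
\bar f'=\fint\Big(\hat f_z+\sum_iY^i_z\hat f_{y_i}\Big)ds,\qquad
\bar f''\geq\fint\sum_iY^i_{zz}\hat f_{y_i}\,ds .
\]
Using Lemmas \ref{lem:simplex} and \ref{lem:profile} and $F\geq0$, we get
\begin{align*}
\big(\cD(f)+\langle f_*,f\rangle\big)\int p\,dz
&\geq\int F\bar f''\,dz+\int p\fint\sum_i(Y^i-zY^i_z)\hat f_{y_i}\,ds\,dz\\
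&\geq\int p\sum_i\fint V(z,s_i)\,\hat f_{y_i}\,ds\,dz,
\end{align*}
where
\[
V\coloneqq Y-zY_z+\frac Fp\,Y_{zz}.
\]

The function $V$ is odd in $s$. By \eqref{eq:acc}, \eqref{eq:margin} and Proposition \ref{prop:obs}(3), it is nonnegative for $s\geq0$ as soon as $r\geq\frac32CC_0$. In the $i$-th term, pair $s_i$ with $-s_i$. The integrand becomes $V$ times the difference of the values of $\hat f_{y_i}$ at $y_i=Y$ and $y_i=-Y$. This difference is nonnegative by convexity. So every term is nonnegative.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

\begin{proof}
By Laplace's method, $\int_Ip\big/\int p\to1$ as $r\to\infty$. Fix $r$ so large that this ratio is at least $1-\eps$ and Proposition \ref{prop:opt} applies.

The function $f_*$ is nonzero, has mean zero, and satisfies $\cD(f_*)=-\|f_*\|^2$. Approximate it uniformly by rational PL convex functions. This shows that $M$ is K-unstable and that the supremum in \eqref{eq:Don} is at least $\|f_*\|$. By (R1) and (R2), there is a unique optimal destabilizer $\ell$, and
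\begin{equation}\label{eq:lower}
-\mathbf M(\ell)\geq\sup_{(\cX,\cL)}\frac{-\DF(\cX,\cL)}{\|(\cX,\cL)\|}\geq\|f_*\| .
\end{equation}
By uniqueness, $\ell$ is invariant under the compact torus. By (R3), it has the form $u_0+tf$ with $f$ convex and $\|f\|=1$.

We now identify $f$. Let $H_0=(D^2u_0)^{-1}$, and let $S_0$ be the scalar curvature of $u_0$. For $0<\tau<1$ and the symplectic potential $u$ of any smooth metric, concavity of $\log\det$ gives
\[
\log\det D^2u\leq\log\det D^2u_0+\tau H_0^{ij}u_{ij}+C_\tau .
\]
Insert this into \eqref{eq:Ken}, and use \eqref{eq:ibp} and \eqref{eq:opt}. We obtain
\begin{align*}
\mathcal M(u)&\geq(1-\tau)\cD(u)+\tau\langle S_0-n,u\rangle-C'_\tau\\
&\geq-(1-\tau)\langle f_*,u\rangle+\tau\langle S_0-n,u\rangle-C'_\tau .
\end{align*}
The last expression is continuous in $L^1(P)$. By (R3) and (R4), the resulting lower bound holds for all invariant potentials in $\mathcal E^2$. Take slopes along $\ell$ and let $\tau\to0$. This gives
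\[
-\mathbf M(\ell)\leq\langle f_*,f\rangle\leq\|f_*\| .
\]
Comparing with \eqref{eq:lower}, all these inequalities are equalities, and $f=f_*/\|f_*\|$. Together with Proposition \ref{prop:obs}(2), this proves (1). It also shows that the supremum in \eqref{eq:Don} is $\|f_*\|$.

Suppose that $\ell=\{\phi_t\}$ is finitely generated. Then $e^{m\phi_t}$ is uniformly comparable to $\sum_i|s_i|^2e^{t\lambda_i}$. Average both over the compact torus, which leaves $\phi_t$ unchanged. In logarithmic coordinates $v$ on the open orbit we get
\[
\phi_t(v)=\frac1m\max_\alpha(\alpha\cdot v+t\lambda'_\alpha)+O(1).
\]
Here $\alpha$ runs over the lattice points of $mP$, and $\lambda'_\alpha$ is the largest $\lambda_i$ such that the monomial $\alpha$ occurs in $s_i$. Taking Legendre transforms, we find $u_0+tf=tf_0+O(1)$, where $f_0$ is the lower convex envelope of the finitely many points $(\alpha/m,-\lambda'_\alpha/m)$. So $f=f_0$ is PL. This contradicts $f_*''>0$ on $I$.

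If a test-configuration attained the supremum, then by (R2) its ray would be optimal after normalization. By uniqueness it would equal $\ell$, and $\ell$ would be finitely generated. This proves (2).

Finally, apply \eqref{eq:ibp} to $f_*$ and use $\cD(f_*)=-\|f_*\|^2$. We get
\[
\|S-n\|^2=\|f_*\|^2+\|S-n+f_*\|^2+2\fint_PH^{zz}f_*'' .
\]
The measure $f_*''$ is nonnegative, and it has a positive lower bound on $I$. Since $H^{zz}$ is a constant multiple of $|\xi|_\omega^2$, this proves (3).
\end{proof}

\end{document}
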